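\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{pro}{Proposition}[subsection]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{rem}[pro]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ep}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\title{The spectrum of an affine variety is absolutely continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

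\begin{document}

\begin{abstract}
Let $X\subset\C^N$ be an algebraic variety of positive dimension, with the induced metric on its regular part. We prove that its Laplacian has no eigenvalue and has purely absolutely continuous spectrum. Nothing is assumed about the singularities of $X$ or its behaviour at infinity.
\end{abstract}

\maketitle

\section{Introduction}

In 1943, F. Rellich \cite{re} showed that a square integrable solution of $\Delta u+\lambda u=0$, $\lambda>0$, outside a Euclidean ball vanishes. T. Kato \cite{ka} extended this to decaying potentials. Deciding which noncompact spaces have no eigenvalue embedded in the continuous spectrum has been a basic problem of spectral geometry ever since. Containing arbitrarily large flat balls is not enough \cite{kl}; see \cite{kr} for a recent survey.

On Riemannian manifolds, R. Melrose \cite{me} treated asymptotically conical ends. More flexible criteria are due to H. Donnelly \cite{do}, H. Kumura \cite{ku}, K. Ito and E. Skibsted \cite{is1,is2}, and W. Liu \cite{li}.

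A parallel theory concerns many-body Hamiltonians, whose interactions extend to infinity along linear subspaces. It rests on the positive commutators of E. Mourre \cite{mo} and an induction on subsystems \cite{pss}. In this setting R. Froese and I. Herbst \cite{fh} excluded positive eigenvalues, and G. M. Graf \cite{gr} and D. Yafaev \cite{ya} built convex functions adapted to the arrangement of subspaces.

The spectral theory of compact algebraic sets was studied by M. Gromov \cite{gro} and by P. Li and G. Tian \cite{lt}. For smooth affine varieties, the spectrum is known to be $[0,\infty)$ as a set, by a theorem on minimal submanifolds \cite{lmmv}. That theorem does not determine the spectral type.

The Riemannian criteria above all require some convexity of a radial function near infinity. They apply to a smooth variety whose projective closure is smooth and transverse to the hyperplane at infinity. A general variety looks quite different. Along the $z$-axis, the smooth surface $xyz=1$ has a neck of size $|z|^{-1/2}$. Its curvature is unbounded, and the squared distance to the origin is not convex outside any compact set. In higher dimension, necks come in families and are nested inside each other. To our knowledge, the absence of eigenvalues was open even for smooth affine surfaces.

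We settle the problem for all complex affine varieties (Theorem \ref{main}). There is no eigenvalue, the spectrum is purely absolutely continuous, and a limiting absorption bound holds.

The geometric part of the proof (section \ref{sec_radius}) constructs two substitutes for the distance to the origin, which are nonlinear analogues of Graf's function. They are not convex, but their Hessians record the rate at which each neck shrinks. The analytic part follows the outline of \cite{fh}. The missing positivity comes from the fact that waves cannot concentrate in necks whose size is comparable to the wavelength, which is proved by induction on the dimension (section \ref{sec_local}).

\section{Definitions and the main result}

The published results on which the proof depends are stated in the Appendix as (A1)--(A6).

\subsection{The Laplacian of an affine variety.}
Let $X\subset\C^N$ be an algebraic set of pure complex dimension $n\ge1$, and put $m=2n$. Our induction produces branched covers even when $X$ is smooth, so we allow them from the start.

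\begin{dfn}
A {\bf finite cover} of $X$ is a covering map with finite fibres $M\to X\setminus Z$, where $Z\subset X$ is an algebraic set of dimension $<n$ containing the singular locus. We give $M$ the pull-back of the Euclidean metric. Its {\bf Laplacian} $H_M=-\Delta$ is the self-adjoint operator associated with the form $\int_M|\nabla u|^2$ on $W^{1,2}(M)$.
\end{dfn}

The basic example is $M=X_{reg}$. By Lemma \ref{density} below, $H_M$ is the Friedrichs Laplacian, and it does not change when $Z$ is enlarged.

\subsection{The main theorem.} Write $r=|x|$.

\begin{thm}\label{main}
Let $M$ be a finite cover of $X$.
\begin{enumerate}
\item $H_M$ has no eigenvalue.
\item For every compact $J\subset(0,\infty)$ and every $R_0$ there is $C$ such that
$$\int_M\frac{|(H_M-z)^{-1}f|^2}{(2+r)\log^{3/2}(2+r)}\le C\int_M|f|^2$$
whenever $\operatorname{Re}z\in J$, $0<|\operatorname{Im}z|\le1$, and $f$ is supported in $\{r\le R_0\}$.
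\item The spectrum of $H_M$ is $[0,\infty)$ and is purely absolutely continuous.
\end{enumerate}
\end{thm}

It is proved in section \ref{sec_proof}.

\medskip

{\bf Notations and conventions.} We put $L=\log r$. Functions and subsets of $\C^N=\R^{2N}$ are pulled back to $M$ without mention, and balls are Euclidean balls. Positive constants $C,c$ may change from line to line, and $f\sim g$ means $cf\le g\le Cf$. Symmetric bilinear forms are identified with endomorphisms. Statements involving the stratification or the radius functions of section \ref{sec_radius} are meant for $r$ large.

An {\bf $A$-frequency} is a locally Lipschitz function $k$, defined for large $r$, with $k\ge1/A$ and $|\nabla k|\le Ak/r$. Given $k$, we write $e(v)=|\nabla v|^2+k^2|v|^2$.

\section{Radius functions}\label{sec_radius}

The goal of this section is Theorem \ref{radius}. Seen from a given point, $X$ has features of several sizes $s_0\ge s_1\ge\cdots$. We look for a gradient field, almost tangent to $X$, that dilates the feature of size $s_i$ at a rate close to $\log s_i$. Such rates respect every monomial relation between the sizes. For this reason they can be realized on finite configurations of points. We write down an explicit function with these rates, and then use a Lipschitz stratification to correct it.

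\subsection{Strata and scales.}

\begin{lem}\label{curv}
One can enlarge $Z$ so that the second fundamental form of $X\setminus Z$ satisfies $|\II|\le C/\dist(\cdot,Z)$.
\end{lem}

\begin{proof}
The parts at infinity of the pure $n$-dimensional algebraic sets of degree at most $\deg X$ form a compact family, by (A4). So there are finitely many generic linear maps $\pi_a:\C^N\to\C^n$ such that, on each of these sets, $|x|=O(1+|\pi_ax|)$ for some $a$. Add to $Z$ a point of $X$ and the critical loci of the $\pi_a|_{X_{reg}}$.

Suppose that $|\II|\dist(\cdot,Z)$ is unbounded. The usual point-picking argument gives points $x_\nu$ and $R_\nu\to\infty$ such that, with $\lambda_\nu=|\II(x_\nu)|$, the ball $B(x_\nu,R_\nu/\lambda_\nu)$ misses $Z$ and $|\II|\le2\lambda_\nu$ on it. A subsequence of the pointed manifolds $\lambda_\nu(X-x_\nu)$ converges to a connected, properly immersed complex manifold $\Sigma$ that is not an affine subspace. Its image lies in an algebraic set of dimension $n$ and degree at most $\deg X$. Choose $\pi_a$ for that set. It is proper on $\Sigma$, so its Jacobian is not identically zero, and by Hurwitz's theorem the Jacobian has no zero. Hence $\pi_a:\Sigma\to\C^n$ is an isomorphism. Its inverse has linear growth and is therefore affine, a contradiction.
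\end{proof}

Fix such a $Z$. By (A1), there is a filtration by closed globally subanalytic sets
$$0\in X^0\subset X^1\subset\dots\subset X^m=(X\cap\{r\ge1\})\cup\{0\}$$
with the following properties. Each $S^j=X^j\setminus X^{j-1}$ is an analytic manifold of real dimension $j$, possibly empty. The set $Z\cap\{r\ge1\}$ is a union of components of the $S^j$. Finally, calling a vector field {\bf stratified} if it is tangent to the $S^j$:

\medskip
\noindent{\bf (E)} {\it If $X^{j-1}\subset Q\subset X^j$, every stratified $1$-Lipschitz field on $Q$ extends to a stratified $C$-Lipschitz field on $X^m$.}
\medskip

Put $d_j=\dist(\cdot,X^j)$, $Y=X^{m-2}$ and $d=d_{m-2}$. Then $d_0\sim r$, and $|\II|\le C/d$ on $X\setminus Y$. Let $P_x$ be the orthogonal projection onto the tangent space of the stratum through $x$. Applying (E) to $X^{j-1}\cup\{y\}$, with the zero field on $X^{j-1}$, gives
\begin{equation}\label{verdier}
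|P_x^\perp P_y|\le C\,|x-y|/d_{j-1}(y)\qquad(y\in S^j,\ x\in X).
\end{equation}
Thus, within distance $c\,d_{j-1}(y)$ of $y$, the manifold $S^j$ is a union of disjoint, almost parallel graphs of curvature $O(1/d_{j-1})$. We call them {\bf sheets}.

Fix a small $c_0>0$. A {\bf foot} of $x\in\C^N$ on $S^j$ is a point $y\in S^j$ with $|x-y|<c_0d_{j-1}(x)$ and $P_y(x-y)=0$. It is the point of its sheet nearest to $x$. By (A3), the number of feet is bounded by some $p_0$.

The {\bf levels} are $0$ and the pairs $(j,p)$ with $1\le j\le m-2$ and $1\le p\le p_0$. Order them by increasing $j$, then by decreasing $p$, and number them $0,\dots,I$. Write $[j]$ for the level $(j,1)$, and $[0]=0$. Put $s_0=r$. For $i=(j,p)$, let $s_i(x)$ be the distance from $x$ to its $p$-th nearest foot on $S^j$, or $c_0d_{j-1}(x)$ if there are fewer than $p$ feet. These functions are locally $1$-Lipschitz, and
$$s_0\ge s_1\ge\dots\ge s_I,\qquad s_{[j]}\sim d_j.$$

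Suppose that $i=(j,p)$ and that $s_i/s_{i-1}$ is small at $x$. Then exactly $p$ feet $y_1,\dots,y_p$ on $S^j$ lie within distance $s_i$. We call them the {\bf feet of level $i$}, and write $P_{(i)}=P_{y_1}$. The function $\sigma_i^2=\frac1p\sum|x-y_a|^2$ is smooth there, and
\begin{equation}\label{sigma}
\nn_i:=\nabla\tfrac12\sigma_i^2=\frac1p\sum_a(x-y_a),\qquad d\nn_i=P_{(i)}^\perp+O(s_i/s_{i-1}).
\end{equation}
Gluing with a Whitney regularization of $s_i$, we extend $\sigma_i$ smoothly to $\{s_i>0\}$, with $\sigma_i\sim s_i$, $|\nabla\sigma_i|\le C$ and $|\nabla^2\sigma_i|\le C/s_i$. We set $\sigma_0=r$, $\nn_i=\sigma_i\nabla\sigma_i$ and $t_i=\log\sigma_i$.

\medskip

We shall compare a point with some of its feet. Let $x\in X\setminus X^{j-1}$, with $j\le m-1$, and let $G$ be large. Call $\log(s_{i-1}/s_i)$ the {\bf gap} of level $i$, and consider the levels $1\le i\le[j-1]$. By the pigeonhole principle, there is $G_1\in[cG,G]$ such that the gaps smaller than $G_1$ add up to at most $G_1/(10m)$. Let $i_1<\dots<i_l$ be the remaining levels, and let $y_a$ be a foot of level $i_a$ with $|x-y_a|=s_{i_a}$. Put $i_0=0$ and $y_0=0$. We call $\Gamma=\{y_0,\dots,y_l\}$ a {\bf chain} of $x$ in $X^{j-1}$. It satisfies
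\begin{equation}\label{chain}
|y_a-y_{a'}|\sim|x-y_a|\quad(a<a'),\qquad|x-y_l|\le Ce^{G_1/10}d_{j-1}(x).
\end{equation}

\begin{lem}\label{extend}
Every stratified $1$-Lipschitz field on $\Gamma$ extends to a stratified $Ce^{G_1/10}$-Lipschitz field on $X^m$. The same holds for $\Gamma\cup\{y\}$, if $y$ is a foot of $x$ on $S^j$.
\end{lem}

\begin{proof}
If a point $z$ of the set lies on $S^h$, $h\ge1$, then another one lies on $X^{h-1}$, within distance $Ce^{G_1/(10m)}d_{h-1}(z)$ of $z$. So, once the field is extended to $X^{h-1}$, adding the given values on $S^h$ multiplies its Lipschitz constant by at most $Ce^{G_1/(10m)}$. Apply (E) for $h=1,\dots,m$.
\end{proof}

\subsection{Rates.}
We first determine at which rates finitely many vectors can be dilated simultaneously.

\begin{lem}\label{motion}
Let $\Sigma$ be an analytic manifold, let $\xi_0,\dots,\xi_l:\Sigma\to\R^{2N}\setminus\{0\}$ be analytic maps, and let $\zeta$ be a bounded analytic map on $\Sigma$, all globally subanalytic. There is a finite set $\mathcal F$ of linear forms on $\R^{l+1}$ with the following property. Let $p\in\Sigma$, $u=(\log|\xi_a(p)|)_a$, $A\ge1$, and let $D$ be large. Suppose that $\gamma\in\R^{l+1}$ satisfies, for all $g\in\mathcal F$,
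$$|g(\gamma)|\le A|g(u)|,\qquad g(\gamma)=0\ \text{ if }|g(u)|\le D.$$
Then there is $v\in T_p\Sigma$ with
$$|d\xi_a(v)-\gamma_a\xi_a|\le CAe^{-cD}|\xi_a|,\qquad|d\zeta(v)|\le CAe^{-cD}.$$
\end{lem}

\begin{proof}
Adding the maps $\xi_a/|\xi_a|$ to $\zeta$, we may assume that the $\xi_a$ are positive functions. After partitioning $\Sigma$ and inverting some $\xi_a$, they are bounded. We may also take $\Sigma$ bounded. Apply (A2) to the graph of $(\xi,\zeta)$. This reduces us to the case where $\Sigma=(0,1)^k$, $\zeta$ is analytic near the closed cube, and each $\xi_a$ is a monomial times a unit there. Then
$$u=\sum_h(\log p_h)w_h+O(1)$$
for fixed vectors $w_h\in\R^{l+1}$. Let $\mathcal F$ contain equations for the span of each subset of the $w_h$, including the empty one.

Assume $p_1\le\dots\le p_k$, and let $W_h$ be the span of $w_1,\dots,w_h$. Let $h_0\ge0$ be the number of indices with $|\log p_h|\ge cD$. If $c$ is small, the equations of $W_{h_0}$ satisfy $|g(u)|\le D$, so $\gamma\in W_{h_0}$. For $h\le h_0$ we have
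$$\dist(\gamma,W_{h-1})\le CA\dist(u,W_{h-1})\le CA|\log p_h|.$$
By descending induction on $h$, we get $\gamma=\sum_{h\le h_0}a_hw_h$ with $|a_h|\le CA|\log p_h|$. The vector $v=\sum_{h\le h_0}a_hp_h\partial_h$ has norm at most $CAe^{-cD/2}$, and it dilates the monomials exactly at the rates $\gamma_a$.
\end{proof}

The rate at a given scale must not depend on the finer scales. To arrange this, we lift a map one coordinate at a time, interpolating between consecutive graphs whose differences are controlled by the induction hypothesis. This device comes from G. Valette's construction of Lipschitz retractions \cite{va}. Here it is applied in logarithmic coordinates.

\begin{lem}\label{rates}
Let $b\ge0$, and let $\G$ be a finite set of linear forms in $(t_0,\dots,t_I)$ containing all $t_i-t_k$ and $t_i+bt_0$. There are $\delta_0,C>0$ with the following property. Let $D=D(t_0)$ be a $1$-Lipschitz function with $1\le D\le\delta_0t_0$ for $t_0$ large. Then there is a smooth map $\Lambda=(\Lambda_0,\dots,\Lambda_I)$, defined for $t_0$ large, such that:
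\begin{enumerate}
\item $\Lambda_0=t_0$, and $\Lambda_i$ depends only on $t_0,\dots,t_i$ and is nondecreasing in $t_i$.
\item $|\Lambda|\le Ct_0$ and $|\nabla\Lambda|+|\nabla^2\Lambda|\le C$.
\item For $g\in\G$, we have $g(\Lambda(t))=0$ if $|g(t)|\le D$, and $0\le g(\Lambda(t))/g(t)\le C$ otherwise.
\item $|\Lambda_i-t_i|\le CD$ if $t_0\ge\dots\ge t_i\ge-bt_0$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to find a Lipschitz map for a large multiple of $D$. Indeed, convolution with an even bump function supported in the unit ball then gives (1)--(4).

We argue by induction on $I$. The case $I=0$ is clear if $\delta_0$ is small. Write $t=(t',t_I)$. After normalization, the forms that involve $t_I$ are $t_I-\eta_a(t')$. Apply the induction hypothesis, with $4D$, to the other forms and to all differences $\eta_a-\eta_{a'}$. This gives $\Lambda'$. The numbers $\eta_a(\Lambda'(t'))$ are in the same weak order as the $\eta_a(t')$.

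Let $\eta(t')<\eta^+(t')$ be consecutive values, and put $w=(\eta^+-\eta)(t')$ and $w'=(\eta^+-\eta)(\Lambda'(t'))$. Then $0\le w'\le Cw$, and $w'=0$ if $w\le4D$. For $t_I$ between these two values, set
$$\Lambda_I=\eta(\Lambda'(t'))+w'\,\Theta\Big(\frac{t_I-\eta(t')-D}{w-2D}\Big),\qquad\Theta(s)=\min(1,\max(0,s)),$$
omitting the last term if $w\le4D$. Above and below all the graphs, extend $\Lambda_I$ independently of $t_I$. This function is continuous, and it is Lipschitz because $w'\le Cw$. It equals $\eta_a(\Lambda'(t'))$ whenever $|t_I-\eta_a(t')|\le D$. Together with monotonicity, this gives (3). The other assertions follow from the formula.
\end{proof}

Fix $b\ge0$. For each product of at most $I+3$ strata, apply Lemma \ref{motion} to the manifold of tuples $(x,y_0,\dots,y_l)$ with all $y_a\ne x$, taking $\xi_a=x-y_a$ and $\zeta=P_x$. Let $\G$ consist of the forms required in Lemma \ref{rates} and of all $g(t_{i_0},\dots,t_{i_l})$, where $g$ is one of the resulting forms and the $i_a$ are arbitrary levels. Take $\Lambda$ from Lemma \ref{rates}, with one of the two choices
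$$\text{(I)}\quad D\text{ a large constant},\qquad\qquad\text{(II)}\quad D=\delta_0t_0.$$

{\bf Convention.} In this section, $\ep$ denotes any quantity $Ce^{-cD}$, where $C$ and $c$ depend neither on the point nor on the choice of $D$. Chains are taken with $G=c'D$, where $c'$ is so small that $e^G\ep$ is again of the form $\ep$ for every $\ep$ obtained earlier. There are finitely many such steps.

\begin{cor}\label{move}
There is $\eta\in(0,1)$ with the following property. Let $x\in X$ and $y_0,\dots,y_l\in X^m$, with $l\le I+1$. Let $t\in\R^{I+1}$ and levels $i_a$ satisfy $\big|\log|x-y_a|-t_{i_a}\big|\le\eta D$. Let $\gamma$ be $\Lambda(t)$ or some $\partial_i\Lambda(t)$. Then there are vectors $E(x),E(y_a)$, tangent to the strata, with
$$|E(x)-E(y_a)-\gamma_{i_a}(x-y_a)|\le\ep|x-y_a|,\qquad|\nabla_{E(x)}P|\le\ep.$$
\end{cor}

\begin{proof}
For $g\in\G$, we have $g(\gamma)=0$ if $|g(t)|<D$, and $|g(\gamma)|\le C|g(t)|$ in all cases. If $\eta$ is small, Lemma \ref{motion} applies with $D/2$.
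\end{proof}

\subsection{The model function.}
Put $\ell_i(x)=\Lambda_i(t(x))$ and $\beta_i(x)=\partial_i\Lambda_i(t(x))$. Thus $\ell_0=L$, $\beta_0=1$ and $0\le\beta_i\le C$. For $i\ge1$, both $\ell_{i-1}-\ell_i$ and $\beta_i$ vanish unless $s_i\le Ce^{-D}s_{i-1}$. Moreover,
\begin{equation}\label{gap}
0\le\ell_{i-1}-\ell_i\le C\log\frac{s_{i-1}}{s_i},\qquad\text{hence}\qquad(\ell_{i-1}-\ell_i)\frac{s_i}{s_{i-1}}\le\ep.
\end{equation}
Let $\Phi_0(r)=\frac12r^2\log r-\frac14r^2$, and define $\Phi^0=\Phi_0(r)+\sum_{i\ge1}\psi_i$, where
$$\psi_i=\int_{t_i}^{t_{i-1}}\big(\Lambda_{i-1}(t)-\Lambda_i(t_0,\dots,t_{i-1},s)\big)e^{2s}\,ds,\qquad t=t(x).$$
The integrand vanishes for $|s-t_{i-1}|\le D$. So $\psi_i$ and its first two derivatives in $t_0,\dots,t_{i-1}$ are $O(\ep s_{i-1}^2)$, while $\partial\psi_i/\partial t_i=(\ell_i-\ell_{i-1})\sigma_i^2$. With $\ell_{-1}=0$, the chain rule gives
\begin{equation}\label{V0}
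V^0:=\nabla\Phi^0=V_I+U_0,\qquad V_i=\sum_{k\le i}(\ell_k-\ell_{k-1})\nn_k,
\end{equation}
where $|U_0|\le\ep r$ and $|dU_0|\le\ep$. By (\ref{sigma}) and (\ref{gap}), on $\{s_i>0\}$ we have
\begin{equation}\label{dV}
dV_i=\ell_i\,\Id+\sum_{1\le k\le i}(\ell_{k-1}-\ell_k)P_{(k)}+\sum_{0\le k\le i}\beta_k\nabla\sigma_k\otimes\nabla\sigma_k+O(\ep).
\end{equation}
In particular $|dV^0|\le CL$ off $Y$, and $\Phi^0$ extends across $Y$ as a locally $C^{1,1}$ function. Formula (\ref{V0}) remains true on $Y$ if the terms with $s_k=0$ are read as zero. Note also that
\begin{equation}\label{close}
\Phi^0=\Phi_0(r)+O(\ep r^2),\qquad V^0=Lx+O(\ep r).
\end{equation}

The next lemma says that $X$ is almost conical at the scales where the rate varies.

\begin{lem}\label{radial}
Let $x\in X$ and $s_i(x)>0$. Then $\beta_i|P_x^\perp\nabla\sigma_i|\le\ep$. If $i\ge1$, the same holds with $\beta_i$ replaced by $\partial_i\Lambda_i(t')$, where $t'$ is obtained from $t(x)$ by changing $t_i$ by at most $\eta D/3$.
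\end{lem}

\begin{proof}
For $i=0$, apply Corollary \ref{move} to $x$ and $y_0=0$, with $\gamma=\partial_0\Lambda$. Now let $i=(j,p)$ and $\beta=\partial_i\Lambda_i(t')\ne0$, so that $s_i\le\ep s_{i-1}$. It suffices to show that $\beta|P_x^\perp(x-y)|\le\ep s_i$ for each foot $y$ of level $i$. We may assume $|x-y|\ge e^{-\eta D/3}s_i$.

Take a chain $\Gamma$ of $x$ in $X^{j-1}$, and apply Corollary \ref{move} to $x$ and $\Gamma\cup\{y\}$, with $\gamma=\partial_i\Lambda(t')$. Since $\gamma_k=0$ for $k<i$, the field $E$ is $\ep$-Lipschitz on $\Gamma\cup\{y\}$. By Lemma \ref{extend}, it extends from this set to a stratified $\ep$-Lipschitz field $W$. The vector $E(x)-W(x)$ is tangent to the stratum at $x$, and it equals $\beta(x-y)+O(\ep s_i)$.
\end{proof}

\begin{lem}\label{pair}
Suppose that $\kappa=s_i(x)/s_{i-1}(x)$ is positive and small, and let $y$ be a foot of $x$ of level $i$. Then
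$$|V^0(x)-V^0(y)-\ell_i(x)(x-y)|\le(C\kappa^{1/2}+\ep)\,s_i(x).$$
\end{lem}

\begin{proof}
Write $s=s_i(x)$. The term $U_0$ contributes $O(\ep s)$. So do the terms of (\ref{V0}) with $k>i$, by (\ref{gap}).

For $k<i$, the quantities $t_k,\ell_k,\beta_k,\nabla\sigma_k$ vary by $O(\kappa)$ along the segment $[y,x]$. This segment is normal to the stratum at $y$. Hence (\ref{verdier}) gives $|P_{(k)}(x-y)|\le Cs\,s_k/s_{k-1}$, and Lemma \ref{radial} at $y$ gives $\beta_k|\nabla\sigma_k\cdot(x-y)|\le(\ep+C\kappa)s$. Integrating (\ref{dV}), we get
$$V_{i-1}(x)-V_{i-1}(y)=\ell_{i-1}(x)(x-y)+O((\ep+\kappa)s).$$

There remains the term $a\,\nn_i$, where $a=\ell_i-\ell_{i-1}$. By (\ref{sigma}), $\nn_i(x)-\nn_i(y)=x-y+O(\kappa s)$, and $|a(x)|\le C\log(1/\kappa)$. So we only need to bound $(a(x)-a(y))\nn_i(y)$ when $s_i(y)>0$. Up to $O(\kappa s)$, this vector is
$$\nn_i(y)\int_{t_i(y)}^{t_i(x)}\partial_i\Lambda_i(t_0(y),\dots,t_{i-1}(y),\tau)\,d\tau.$$
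Let $h$ be the length of the interval of integration. If $h\ge\eta D/3$, the vector is $O(he^{-h}s)=O(\ep s)$. Otherwise, its normal part at $y$ is $O(\ep s)$ by Lemma \ref{radial}. Its tangential part is $O(D\kappa s)$ by (\ref{verdier}), and vanishes unless $\kappa\le Ce^{-D/2}$.
\end{proof}

\subsection{Making the gradient tangent to the strata.}
Call a locally $C^{1,1}$ function $\psi$ {\bf negligible} if $|\nabla^a\psi|\le\ep r^{2-a}$ for $a=0,1,2$. Since $\ep$ may depend on $r$, ``$\ep$-Lipschitz'' for the fields $\nabla\psi$ and $w$ below refers to pairs of points with comparable $r$.

\begin{lem}\label{defect}
Let $1\le j\le m-1$ and let $\psi$ be negligible. Suppose that $V=V^0+\nabla\psi$ is stratified on $X^{j-1}$, and put $w(x)=P_x^\perp V(x)$. Then $|w|\le\ep d_{j-1}$ on $X$. If $j\le m-2$, then $w$ is $\ep$-Lipschitz on $X^j$.
\end{lem}

\begin{proof}
Set $V(0)=0$. Let $x\in X\setminus X^{j-1}$, and take a chain $\Gamma$ of $x$ in $X^{j-1}$. Let $E$ be given by Corollary \ref{move} with $\gamma=\Lambda(t(x))$. By Lemma \ref{pair} and (\ref{close}),
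$$|(V-E)(x)-(V-E)(y_a)|\le(Ce^{-G_1/2}+\ep)|x-y_a|.$$
The field $V-E$ is stratified on $\Gamma$. Extend it by Lemma \ref{extend} to a field $W$, which is $\ep$-Lipschitz. Comparing at $y_l$ and using (\ref{chain}), we obtain
\begin{equation}\label{VEW}
|V(x)-E(x)-W(x)|\le Ce^{G_1/5}(e^{-G_1/2}+\ep)\,d_{j-1}(x)\le\ep\,d_{j-1}(x).
\end{equation}
This proves the first assertion.

Now let $x\in S^j$. We first bound the derivative of $w$ along a sheet, in a unit direction $\tau$:
$$\nabla_\tau w=P_x^\perp\nabla_\tau V+(\nabla_\tau P^\perp)V(x).$$
The first term is $O(\ep)$ by (\ref{dV}), (\ref{verdier}), (\ref{gap}) and Lemma \ref{radial}. In the second, (\ref{verdier}) and (\ref{VEW}) allow us to replace $V(x)$ with $E(x)+W(x)$. Since $W$ is stratified and $\ep$-Lipschitz, $|(\nabla_\tau P^\perp)W(x)|\le\ep$. By the symmetry of the second fundamental form of $S^j$, we have $|(\nabla_\tau P)E(x)|=|(\nabla_{E(x)}P)\tau|\le\ep$. Thus $|\nabla_\tau w|\le\ep$.

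Next, let $x'\ne x$ be a foot of $x$ on $S^j$, with $|x-x'|=s_i(x)$. We claim that $|w(x)-w(x')|\le\ep|x-x'|$. Let $\ep_1$ be the quantity in the first assertion. The claim is clear if $|x-x'|\ge\ep_1^{1/2}d_{j-1}(x)$. Otherwise, the gaps of the levels in $([j-1],i]$ add up to at least $cD$. The pigeonhole argument used for chains then gives a level $i'$ in this range whose gap is at least $G_1$, with $s_{i'}\le e^{G_1/10}s_i$. Thus $\ell_{i'}(x)=\ell_i(x)$, and $x'$ is a foot of level $i'$. By Lemma \ref{pair},
$$V(x)-V(x')=\ell_i(x)(x-x')+O(\ep|x-x'|).$$
Include $x'$ in the tuple when choosing $E$. Then $Q=V-E-W$ satisfies $|Q(x)-Q(x')|\le\ep|x-x'|$. As $w=P^\perp Q$ at both points, the claim follows from (\ref{verdier}) and (\ref{VEW}).

Any two points of $S^j$ at distance at most $c\,d_{j-1}$ can be compared by passing to a foot and then moving along a sheet. All other pairs of points of $X^j$ are covered by the first assertion.
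\end{proof}

\begin{pro}\label{Phi}
There is a negligible $\psi$ such that the gradient $V$ of $\Phi=\Phi^0+\psi$ is stratified on $Y$ and satisfies $|P_x^\perp V|\le\ep d$ on $X$.
\end{pro}

\begin{proof}
By Lemma \ref{defect}, it suffices to pass from $X^{j-1}$ to $X^j$ for $1\le j\le m-2$.

Cover $S^j$ by Whitney balls of radius a small multiple of $d_{j-1}$. Colour them with finitely many colours, so that balls of the same colour are far apart relative to their radii, and number the sheets in each ball. This writes $S^j=K_1\cup\dots\cup K_h$, where two points $x,y\in K_a$ with $|x-y|\le c\,d_{j-1}(x)$ lie on the same sheet.

Suppose that $w=P^\perp V$ already vanishes on $K'=X^{j-1}\cup K_1\cup\dots\cup K_{a-1}$. We claim that
$$|w(x)\cdot(y-x)|\le\ep|x-y|^2\qquad(x,y\in K'\cup K_a).$$
We may assume $x\in K_a$. If $y\in K'$, or if $|x-y|\ge c\,d_{j-1}(x)$, then $|w(x)|\le\ep|x-y|$ by Lemma \ref{defect}. Otherwise $|P_x^\perp(y-x)|\le C|x-y|^2/d_{j-1}$, while $|w|\le\ep d_{j-1}$. This proves the claim.

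Since $w$ is $\ep$-Lipschitz, (A5) gives, on each dyadic annulus, a negligible function with value $0$ and gradient $w$ on $K'\cup K_a$. These values and gradients are unchanged when the functions are glued by a dyadic partition of unity. Subtracting the result makes $w$ vanish on $K'\cup K_a$.
\end{proof}

\subsection{The Hessian of the radius.}
Define $\rho$ by $\Phi_0(\rho)=\Phi$. We call it a {\bf radius of type I or II} for the parameter $b$, according to the choice of $D$. Put $\omega=\rho\log\rho$, so that $\omega\nabla\rho=\nabla\Phi$.

From now on, gradients and Hessians on $X\setminus Y$ are intrinsic. Let $\K=\omega\Hess\rho$, which is defined almost everywhere on $X\setminus Y$, and let $\Pi$ be the orthogonal projection of $TX$ onto $(\nabla\rho)^\perp$.

\begin{thm}\label{radius}
There is $\delta\in(0,1)$ such that, with $\epsilon=1$ for type I and $\epsilon=r^{-\delta}$ for type II,
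\begin{equation}\label{rho}
\Big|\frac\rho r-1\Big|+\Big|\nabla\rho-\frac xr\Big|\le\frac{C\epsilon}L,\qquad|\K|\le CL,\qquad\K(\nabla\rho,\nabla\rho)\ge-C\epsilon.
\end{equation}
The trajectories of $\pm\nabla\rho$ in $X\setminus Y$ do not reach $Y$ in finite time. Furthermore, there are decompositions
$$\K=\K_1-\K_2+\K_3,\qquad0\le2\K_2\le(\tr\K_2)\Id,$$
where $q=\tr\K_1$ is locally Lipschitz and $|q|\le CL$, with the following properties.

\smallskip
{\rm Type I.} For each $A$-frequency $k\le Ar^b$ there is a decomposition with
\begin{gather*}
\K_1\ge(\log_+(kd)-\log k-C)\Pi,\qquad|\nabla q|\le Ck,\\
\tr\K_2\le C+C\log_+\frac1{kd},\qquad|\K_3|\le C.
\end{gather*}
Here $C$ depends on $k$ only through $A$.

\smallskip
{\rm Type II.} Let $\mathcal N=\{d\le r^{-b-\delta}\}$. There is a decomposition with
\begin{gather*}
\K_1\ge-bL\,\Pi,\qquad|\nabla q|\le Cr^{b-\delta},\\
\tr\K_2\le CL\,1_{\mathcal N},\qquad|\K_3|\le Cr^{-\delta}+C\,1_{\mathcal N}.
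\end{gather*}
\end{thm}

\begin{proof}
The first estimate follows from (\ref{close}) and Proposition \ref{Phi}. If $y\in Y$ is nearest to $x$, then $V(y)\perp x-y$. Hence $d$ varies at a rate $O(d)$ along the trajectories, locally uniformly.

The Hessian of $\Phi|_X$ differs from the restriction of $dV$ by $\langle V,\II\rangle$, which is $O(\ep)$ by Lemma \ref{curv} and Proposition \ref{Phi}. Let $i=(j,p)$ be a level with $\ell_i\ne\ell_{i-1}$. Since $V$ is stratified and locally $CL$-Lipschitz, $|P_{(i)}^\perp V|\le CLs_i$. Together with (\ref{verdier}), this shows that the range of $P_{(i)}$ is within $O(s_i/s_{i-1})$ of a $j$-dimensional subspace of $T_xX$ containing $\nabla\rho$. Let $\Pi_i\le\Pi$ be the projection onto the orthogonal complement of this subspace. Its rank is $m-j\ge2$.

We have $\K=\Hess\Phi-(\log\rho+1)\,d\rho\otimes d\rho$. So (\ref{dV}), (\ref{gap}) and Lemma \ref{radial} give
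\begin{equation}\label{K}
\K=L\Pi-\sum_{i\ge1}(\ell_{i-1}-\ell_i)\Pi_i+\sum_{i\ge1}\beta_i\,e_i\otimes e_i+O(\ep),
\end{equation}
where $e_i\in T_xX$ has the same length as the ambient gradient of $\sigma_i$. This proves (\ref{rho}).

Given a function $a\le L$, put $\hat\ell_i=\max(\ell_i,a)$ and
$$\hat\K=L\Pi-\sum_{i\ge1}(\hat\ell_{i-1}-\hat\ell_i)\Pi_i\ \ge\ \hat\ell_I\Pi.$$
The first two terms of (\ref{K}) equal $\hat\K-\K_2$, where $\K_2=\sum\gamma_i\Pi_i$ with $\gamma_i\ge0$ and $\sum\gamma_i=(a-\ell_I)_+$. As each $\Pi_i$ has rank at least $2$, we have $2\K_2\le(\tr\K_2)\Id$.

For type I, take $a=\max(-\log k,-bL)=-\log k+O(1)$ and $\K_1=\hat\K$. By Lemma \ref{rates}, $|\ell_i-t_i|\le C$ if $t_i\ge-bL$, and $C(t_i+bL)\le\ell_i+bL\le0$ otherwise. As $t_I=\log d+O(1)$, this gives the bounds on $\K_1$ and $\K_2$. It also shows that $\hat\ell_i=a$ unless $s_i\ge c/k$, whence $|\nabla q|\le Ck$.

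For type II, take $a=-bL$, and let $\K_1$ be the sum of $\hat\K$ and of those terms $\beta_ie_i\otimes e_i$ for which $t_i\ge a$. Where $|t_i-a|<D=\delta_0L$, we have $\ell_i=a$ and $\beta_i=0$. So $q$ is locally Lipschitz, and it depends only on $r$ and on scales $s_i\ge cr^{-b+\delta_0}$. The term $\K_2$ and the remaining $\beta_i$ vanish unless $d\le Cr^{-b-\delta_0}$.
\end{proof}

\section{Estimates near the skeleton}\label{sec_local}

We need to know how much of a solution can lie close to $Y$.

\subsection{Below the wavelength.}
By (A3), for $0<t\le s$,
\begin{equation}\label{tube}
\vol\big(M\cap B(x,s)\cap\{d\le t\}\big)\le Cs^{m-2}t^2.
\end{equation}
The same holds with $Z$ in place of $Y$.

\begin{lem}\label{density}
$C_c^\infty(M\setminus Y)$ is dense in $W^{1,2}(M\setminus Y)=W^{1,2}(M)$. For every ball $B$, the restriction map $W^{1,2}(M)\to L^2(M\cap B)$ is compact.
\end{lem}

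\begin{proof}
Bounded functions with bounded support are dense. By (\ref{tube}), they can be cut off logarithmically near $Y\cup Z$ at an arbitrarily small cost (compare \cite{lt}). By the Sobolev inequality (A6), a bounded family in $W^{1,2}$ has uniformly small $L^2$ mass near $Z$. Away from $Z$, the usual compactness theorem applies.
\end{proof}

\begin{lem}\label{small}
Let $B$ be a ball of radius $1/k$. Suppose that $u\in W^{1,2}(M\cap4B)$ and $|\Delta u|\le Ak^2|u|$. Put $\mathcal I=\int_{4B}k^2|u|^2$. Then $\int_B|\nabla u|^2\le C\mathcal I$ and, for $0<s\le1/2$,
$$\int_{B\cap\{kd\le s\}}k^2|u|^2\le Cs^2\mathcal I,\qquad\int_{B\cap\{kd\le s\}}|\nabla u|^2\le\frac{C\mathcal I}{\log(1/s)}.$$
\end{lem}

\begin{proof}
By (A6) and Moser iteration, $\sup_{2B}|u|^2\le Ck^{m-2}\mathcal I$. With (\ref{tube}), this gives the bound on $u$. The gradient bounds follow from Caccioppoli's inequality
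$$\int\chi^2|\nabla u|^2\le C\int(|\nabla\chi|^2+k^2\chi^2)|u|^2.$$
For the last one, take for $\chi$ a cut-off function of $2B$ multiplied by $\min(1,\log_+(1/kd)/\log(1/s))$, and use (\ref{tube}) again.
\end{proof}

\subsection{At the wavelength.}
We prove Theorem \ref{main} by induction on $n$. {\it From now on, we assume that its assertion $(1)$ holds in dimensions $1,\dots,n-1$.} This is used only in the next proof.

\begin{pro}\label{noconc}
Given $A,K\ge1$, there are $C_K$ and $R$ such that
$$\int e(v)\le8\int_{\{kd\ge K\}}|\nabla v|^2+C_K\int k^{-2}|(\Delta+k^2)v|^2$$
for every $A$-frequency $k$ and every $v$ in the domain of $H_M$ that is supported in $\{r\ge R\}$ and satisfies $kv\in L^2$.
\end{pro}

\begin{proof}
Write $\mathcal Q(v)=\int k^{-2}|(\Delta+k^2)v|^2$. Integration by parts gives $\int e(v)\le4\int|\nabla v|^2+\mathcal Q(v)$. Caccioppoli's inequality gives
$$\int_{\{kd\le K\}}|\nabla v|^2\le C\int_{\{kd\le2K\}}k^2|v|^2+C\mathcal Q(v).$$
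It therefore suffices to prove the following for $j=0,\dots,m-2$: for all $K$ and $\eta>0$, there are $C$ and $R$ such that
\begin{equation}\label{ncj}
\int_{\{kd_j\le K\}}k^2|v|^2\le\eta\int e(v)+C\mathcal Q(v).
\end{equation}
For $j=0$, the left side vanishes if $R$ is large. Suppose that the statement holds for $j-1$ and fails for $j,K,\eta$. We get $k_\nu$ and $v_\nu$, supported in $\{r\ge R_\nu\}$ with $R_\nu\to\infty$, such that $\int e(v_\nu)=1$, $\mathcal Q(v_\nu)\le1/\nu$, and the left side of (\ref{ncj}) is at least $\eta$.

\smallskip
{\it Choice of a centre.} By the case $j-1$, if $K_\nu\to\infty$ slowly enough, the measure
$$\mu_\nu=1_{\{k_\nu d_j\le K,\ k_\nu d_{j-1}\ge K_\nu\}}\,k_\nu^2|v_\nu|^2\vol$$
has mass at least $\eta/2$. The measure $\mu'_\nu=(e(v_\nu)+\nu k_\nu^{-2}|(\Delta+k_\nu^2)v_\nu|^2)\vol$ has mass at most $2$. Push both forward to $\C^N$, and write $B_s(x)=B(x,s/k_\nu(x))$. Fubini's theorem and a covering by small cubes give
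$$\int\frac{\mu_\nu(B_s(x))}{\mu_\nu(B_1(x))}\,d\mu_\nu(x)\le Cs^{2N}\qquad(1\le s\le cR_\nu).$$
Use Chebyshev's inequality for dyadic $s$, and the Besicovitch maximal inequality. We find $x_\nu$ in the support of $\mu_\nu$ such that, for $1\le s\le cR_\nu$,
\begin{equation}\label{typical}
\mu'_\nu(B_s(x_\nu))\le C\mu_\nu(B_s(x_\nu))\le Cs^{2N+1}\mu_\nu(B_1(x_\nu)).
\end{equation}

\smallskip
{\it The limit space.} Translate $x_\nu$ to $0$ and dilate by $k_\nu(x_\nu)$. By (A4), along a subsequence, $X$ and $Z$ converge to algebraic sets $X_\infty$ and $Z_\infty$. Add the singular locus of $X_\infty$ to $Z_\infty$. By Lemma \ref{curv}, the convergence is smooth, with bounded multiplicity, away from $Z_\infty$. By a diagonal argument, the rescaled manifolds $M$ converge there to a finite cover $M_\infty$ of $X_\infty$.

Let $T$ be the limit of the tangent spaces of $S^j$ at a point nearest to $x_\nu$. It has real dimension $j$. The rescaled sets $X^j$ converge to a union of at most $p_0$ translates of $T$. By (E), each constant field in $T$ is a limit of stratified fields whose Lipschitz constants are $O(1/K_\nu)$. Their flows preserve $X$ and $Z$. Hence $X_\infty$ and $Z_\infty$ are invariant under $T$, and therefore under its complex span $T_\C$. Consequently
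$$M_\infty=T\times M',\qquad M'=\R^a\times M'',$$
where $a=\dim_\R T_\C-j$ and $M''$ is a finite cover of a variety of dimension less than $n$. If $a>0$, the Laplacian $H_{M'}$ has no eigenvalue because of the Euclidean factor. If $a=0$, then $M''$ has positive dimension since $j\le m-2$, and the same conclusion follows from the induction hypothesis.

Let $\Omega$ be the part of $M'$ over a ball, so large that $T\times\Omega$ contains the closed $K$-neighbourhood of the limit of $X^j$. The operator $1_\Omega(H_{M'}+1)^{-1}$ is compact, and $H_{M'}$ has no eigenvalue. Hence $\|1_\Omega1_{[s-\theta,s+\theta]}(H_{M'})\|\to0$ as $\theta\to0$, uniformly in $s\le1$. By Fourier transform along $T$, for each $\eta'>0$ there is $C'$ with
\begin{equation}\label{limit}
\|1_{T\times\Omega}\,\varphi\|\le\eta'\|\varphi\|+C'\|(H_{M_\infty}-1)\varphi\|.
\end{equation}

\smallskip
{\it The contradiction.} Normalize the rescaled $v_\nu$ so that $\mu_\nu(B_1)=1$. By (\ref{typical}), a subsequence converges to a function $v$ on $M_\infty$ that is $W^{1,2}$ on bounded sets. No $L^2$ mass is lost near $Z_\infty$, by (A3) and (A6). So $v\ne0$, $\Delta v+v=0$, and
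$$\int_{B_s}e(v)\le C\int_{\overline B_s\cap(T\times\Omega)}|v|^2\le Cs^{2N+1}\qquad(s\ge1).$$
By polynomial growth, there are arbitrarily large $s$ with $\int_{B_{2s}}e(v)\le C\int_{B_s}e(v)$. Let $\varphi$ be obtained by cutting $v$ off between $B_s$ and $B_{2s}$. Since $X_\infty$ is minimal, the cut-off function has Laplacian $O(s^{-2})$. Thus
$$\|\varphi\|+s\|(H_{M_\infty}-1)\varphi\|\le C\|1_{T\times\Omega}\,\varphi\|,$$
which contradicts (\ref{limit}).
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

\subsection{A commutator inequality.}
Let $\rho$ be a radius of either type, with a decomposition of $\K$, and let $k$ be an $A$-frequency. Write $\partial v=\nabla\rho\cdot\nabla v$. Let $h=h(\rho)>0$, $s$ and $U$ be functions, with $\nabla U$ bounded on bounded sets, such that
\begin{gather*}
\rho|h'|+\rho^2|h''|\le Ah,\qquad0\le U\le2k^2,\\
|s|\le AL,\qquad|\nabla s|\le A/r.
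\end{gather*}
Define the multiplier
$$\M v=2h\,\partial v+\mu v,\qquad\mu=h'+\frac h\omega(q+2s).$$

\begin{lem}\label{comm}
Let $v$ be a real function in the domain of $H_M$, with bounded support far from the origin. Then $-\int(\Delta v+Uv)\M v$ is at least
$$\int2h'|\partial v|^2+\int\frac h\omega\Big(2\K_1(\nabla v,\nabla v)+2s|\nabla v|^2+(\omega\,\partial U-2sU)v^2-\Rm\Big),$$
where, with $C_m$ depending only on $m$,
$$\Rm=\Big(C_m|\K_3|+\frac{|\nabla q|}k+C\epsilon+\frac{CL}r\Big)e(v)+2(\tr\K_2)k^2v^2.$$
This also holds for the trivial decomposition $\K_1=\K_2=0$, $\K_3=\K$.
\end{lem}

\begin{proof}
Cut off the field $W=h\nabla\rho$ outside the support of $v$. By Theorem \ref{radius}, it has bounded covariant derivative, and its flow $\varphi_t$ consists of bi-Lipschitz maps of $M\setminus Y$ onto itself. By Lemma \ref{density}, $v\circ\varphi_t\in W^{1,2}(M)$. The function $v$ minimizes $\tilde v\mapsto\int|\nabla\tilde v|^2+2\tilde v\Delta v$. Differentiating along $v\circ\varphi_t$ gives Rellich's identity, with no term from $Y$:
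$$-2\int\Delta v\,Wv=\int2\nabla W(\nabla v,\nabla v)-\Div W\,|\nabla v|^2.$$
Hence $-\int(\Delta v+Uv)\M v$ equals
$$\int2\nabla W(\nabla v,\nabla v)-(\Div W-\mu)(|\nabla v|^2-Uv^2)+(WU)v^2+v\nabla\mu\cdot\nabla v.$$
Here $\nabla W=h'\,d\rho\otimes d\rho+\frac h\omega\K$. By (\ref{rho}),
$$\Div W-\mu=\frac h\omega\big(\tr\K_3-\tr\K_2-2s+O(\epsilon)\big),\qquad|\nabla\mu|\le\frac h\omega\Big(|\nabla q|+\frac{CL}r\Big).$$
The term $(\tr\K_2)|\nabla v|^2-2\K_2(\nabla v,\nabla v)$ is nonnegative, and we drop it.
\end{proof}

We shall take $v=\chi e^Fu$. Here $|\Delta u|\le A|u|$ on $\{r\ge R\}$, the cut-off function $\chi$ is supported in $\{r\ge2R\}$, and $|\nabla F|,|\nabla\chi|\le2k$. Put $\en=e^{2F}e(u)$, so that $e(v)\le C\en$, and $\en\le Ce(v)$ where $\chi=1$, with absolute constants.

\begin{lem}\label{rest}
Let $w>0$ satisfy $|\nabla w|\le Aw/r$. For type I, if $k\le Ar^b$, then
$$\int w\Rm\le C\int_{r\ge R}w\,\en.$$
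For type II, if $r^b/A\le k\le Ar^{b+\delta/2}$ on $\{r\ge R\}$, then
$$\int w\Rm\le C\int_{r\ge R}wL^{-1}\en.$$
\end{lem}

\begin{proof}
On balls of radius $4/k$, the functions $w,k,L,e^F$ are constant up to bounded factors. Apply Lemma \ref{small} on a cover with bounded overlap. For type I, the term $\log_+(1/kd)k^2v^2$ is handled by summing over dyadic values of $kd$. For type II, note that $kd\le Ar^{-\delta/2}$ on $\mathcal N$.
\end{proof}

\subsection{Absence of eigenvalues.}

\begin{thm}\label{rellich}
Let $\lambda>0$. If $u\in W^{1,2}(M\cap\{r>R_0\})$ satisfies $\Delta u+\lambda u=0$, then $u$ vanishes for $r$ large.
\end{thm}

\begin{proof}
We may take $u$ real. For $b\ge0$, consider the property
$$(\mathrm D_b)\qquad\qquad e^{\tau r^{1+b}}u\in L^2\quad\text{for every }\tau.$$
By Lemma \ref{small}, $\nabla u$ then decays in the same way. We prove that $(\mathrm D_b)$ holds for all $b$, and then that $u$ vanishes.

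Let $F=f(\rho)$, $\alpha=f'\ge0$ and $k=(\lambda+\alpha^2)^{1/2}$. All our weights satisfy $|\alpha'|\le A(\alpha k)^{1/2}/\rho$ and $\int\en<\infty$. Let $\zeta\ge0$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\chi$ be the product of $\zeta(L/T)$ and a cut-off function that rises from $0$ to $1$ on $2R\le r\le3R$.

Take $h=\omega$ and $U=\lambda+|\nabla F|^2$. Then $v=\chi e^Fu$ satisfies
\begin{equation}\label{conj}
\Delta v+Uv=\frac\alpha\omega\M v+\theta v+g,
\end{equation}
where $g=e^F[\Delta,\chi]u$ and $\theta=\Delta F-\alpha\mu/\omega=O((\alpha k)^{1/2}/r)$. We have
$$|\theta v\M v|\le\frac\alpha{2\omega}|\M v|^2+\frac{CL}re(v).$$
Since $|\M v|\le C\omega\,\en^{1/2}$ and the derivatives of $\zeta(L/T)$ are $O(1/\omega)$,
$$\int|g\M v|\le C\B+o(1),\qquad\B:=\log R\int_{R\le r\le3R}\en.$$
Here and below, $o(1)$ refers to $T\to\infty$. Finally, (\ref{rho}) gives
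$$\omega\,\partial U-2sU\ge Q-C\epsilon k^2,\qquad Q:=2\omega\alpha\alpha'-2sk^2.$$
After enlarging the constant $C$ in $\Rm$, Lemma \ref{comm} yields
\begin{multline}\label{carleman}
\int2\omega'|\partial v|^2+2\K_1(\nabla v,\nabla v)+2s|\nabla v|^2+Qv^2+\frac\alpha{2\omega}|\M v|^2\\
\le\int\Rm+C\B+o(1).
\end{multline}

\smallskip
{\it Step 1: the estimate of type I.} Suppose that
\begin{equation}\label{adm}
k\le Ar^b,\qquad\omega\alpha\alpha'\ge k^2(\log k-A).
\end{equation}
We claim that
\begin{equation}\label{est1}
\mathcal E:=\int_{r\ge R}\en\le C\B,
\end{equation}
where $R$ and $C$ depend on the weight only through $A$ and $b$.

Use a radius of type I and $s=\log k$, so that $Q\ge-2Ak^2$. In the radial direction, $\omega'+s\ge\log_+(kd)-C$. By (\ref{carleman}), Theorem \ref{radius} and Lemma \ref{rest},
$$\int\log_+(kd)|\nabla v|^2+\frac\alpha\omega|\M v|^2\le C(\mathcal E+\B)+o(1).$$
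We have $|U-k^2|\le Ck^2/L$ and $\alpha/(\omega k^2)\le C/r$. So (\ref{conj}) gives
$$\int k^{-2}|(\Delta+k^2)v|^2\le C(\log R)^{-2}(\mathcal E+\B)+o(1).$$
Proposition \ref{noconc} now shows that
$$\int e(v)\le C\Big(\frac1{\log K}+\frac{C_K}{\log^2R}\Big)(\mathcal E+\B)+o(1).$$
Choose $K$ large, then $R$ large, and let $T\to\infty$. This proves (\ref{est1}).

\smallskip
{\it Step 2: $(\mathrm D_0)$ holds.} Take $\alpha=\tau\zeta(\log\rho/T')^2$ and $f(0)=0$. The weight $F$ is bounded, and (\ref{adm}) holds with $b=0$, uniformly in $T'$. Let $T'\to\infty$ in (\ref{est1}).

\smallskip
{\it Step 3: if $b>0$ and $(\mathrm D_{b'})$ holds for all $b'<b$, then $(\mathrm D_b)$ holds.} Fix $\tau>0$, and take $\alpha=\tau\rho^{b'}$ and $f(0)=0$. Then $\omega\alpha\alpha'=\alpha^2\log(\alpha/\tau)$, so (\ref{adm}) holds uniformly in $b'<b$. Let $b'\to b$ in (\ref{est1}).

\smallskip
{\it Step 4: $(\mathrm D_b)$ implies $(\mathrm D_{b'})$ for some $b'>b$.} Use a radius of type II for the parameter $b$, with
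$$\alpha=\tau\rho^b\big(1-(\log\rho)^{-1/2}\big),\qquad\tau=R^{\delta/2},\qquad s=bL.$$
The constant $A$ can be taken independent of $R$. The gradient terms in (\ref{carleman}) have nonnegative sum. Moreover, $\omega\alpha'/\alpha\ge b\log\rho+\frac12(\log\rho)^{-1/2}$, and $s\lambda\le CbLr^{-2b}\alpha^2$. Hence $Q\ge cL^{-1/2}k^2$ for large $r$. By Lemma \ref{rest},
$$\int_{r\ge3R}L^{-1/2}k^2e^{2F}u^2\le C\int_{r\ge R}L^{-1}\en+C\B.$$
By Lemma \ref{small}, the first term on the right is at most $C\int_{r\ge3R}L^{-1}k^2e^{2F}u^2+C\B$. So the left side is at most $C\B$ for all large $R$. The values of $F$ on $\{r\ge4R\}$ exceed those on $\{R\le r\le3R\}$ by at least $c\tau R^{1+b}$. Therefore
$$\int_{r\ge4R}u^2\le\exp(-cR^{1+b+\delta/2})$$
for all large $R$, which gives $(\mathrm D_{b+\delta/4})$.

\smallskip
{\it Step 5: conclusion.} By Steps 2--4, $(\mathrm D_b)$ holds for every $b$. Fix any radius function, and use the trivial decomposition. For large $r$ we then have $\Rm\le C_0L\,e(v)$, where $C_0$ depends only on the radius function. Take
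$$\alpha=\tau\rho^{b_0},\qquad s=\tfrac12b_0\log\rho,\qquad b_0=4C_0+1,\qquad\tau\ge1.$$
Then $Q\ge\frac12b_0Lk^2$ for large $r$. So (\ref{carleman}) gives $\int_{r\ge3R}\en\le C\B$, with $R$ and $C$ independent of $\tau$. Letting $\tau\to\infty$ shows that $u=0$ on $\{r\ge4R\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} $(1)$]
Each component of $M$ is an unbounded real analytic Riemannian manifold of infinite volume. So $0$ is not an eigenvalue. By Theorem \ref{rellich} and analytic continuation, neither is any $\lambda>0$. This completes the induction on $n$.
\end{proof}

\subsection{Absolute continuity.}

\begin{proof}[Proof of Theorem \ref{main} $(2)$ and $(3)$]
Let $z=\lambda+i\varsigma$ with $\lambda\in J$, and let $u=(H_M-z)^{-1}f$. We may assume that $|\varsigma|$ is small. Take $k=\sqrt\lambda$, $U=\lambda$ and $F=s=0$, so that $\en=e(u)$. Pairing the equation with $u$ gives
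\begin{equation}\label{flux}
|\varsigma|\int\en\le C|\langle f,u\rangle|.
\end{equation}
For $0<\vartheta\le1$, define the bounded functions
$$h_1(t)=\frac{t^2}{(1+\vartheta t^2)\sqrt{\log t}},\qquad h_2(t)=\int_e^tw,\qquad\text{where }w(t)=\frac{h_1(t)}{t\log t}.$$
Both satisfy the conditions imposed on $h$, uniformly in $\vartheta$. Since $t^2/(1+\vartheta t^2)$ is increasing, $h_2\le2h_1\sqrt{\log t}$. Below, $w$ stands for $w(r)$.

Let $v=\chi u$, where $\chi$ rises from $0$ to $1$ on $2R\le r\le3R$, and $R>R_0$. Then $\Delta v+\lambda v=-i\varsigma v+[\Delta,\chi]u$. The multipliers have bounded coefficients, so Lemma \ref{comm} extends by approximation to the real and imaginary parts of $v$. Write $\mathcal W=\int_{r\ge R}w\,\en$. Let $\mathcal O$ denote any quantity bounded by
$$C_R\int_{r\le3R}\en+C_{R,\vartheta}|\langle f,u\rangle|,$$
with $C_R$ independent of $\vartheta$.

Take $b=0$. Apply Lemmas \ref{comm} and \ref{rest} and (\ref{flux}), first with $h_1$ and a radius of type I, then with $h_2$ and a radius of type II. Since $h_1'\ge-w$ and $h_2'=w$, we obtain
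$$\int w\log_+(kd)|\Pi\nabla v|^2\le C\mathcal W+\mathcal O,\qquad\int w|\partial v|^2\le\frac{C\mathcal W}{\sqrt{\log R}}+\mathcal O.$$
By (\ref{rho}), the gradients of the two radii differ by $O(1/L)$. Hence
$$\int_{\{kd\ge K\}}w|\nabla v|^2\le C\Big(\frac1{\log K}+\frac1{\sqrt{\log R}}\Big)\mathcal W+\mathcal O.$$
Now apply Proposition \ref{noconc} to $w^{1/2}v$. Since $X$ is minimal, $|\Delta w^{1/2}|\le Cw^{1/2}/r^2$, and we get
$$\mathcal W\le C\Big(\frac1{\log K}+\frac1{\sqrt{\log R}}+C_K(\varsigma^2+R^{-2})\Big)\mathcal W+\mathcal O.$$
Choose $K$ large, then $R$ large and $|\varsigma|$ small, all independently of $\vartheta$. By Caccioppoli's inequality, we arrive at
\begin{equation}\label{lap}
\int_{r\ge R}w\,\en\le C\int_{r\le4R}|u|^2+C\|f\|^2+C_\vartheta|\langle f,u\rangle|.
\end{equation}

We claim that $\int_{r\le4R}|u|^2\le C\|f\|^2$. If not, there are $z_\nu\to\lambda\in J$ and $f_\nu\to0$ with $\int_{r\le4R}|u_\nu|^2=1$. By (\ref{lap}) and Lemma \ref{density}, a subsequence of $u_\nu$ converges in $L^2$ on bounded sets to a nonzero solution of $\Delta u+\lambda u=0$. For each $\vartheta$, this limit satisfies $\int_{r\ge R}w\,e(u)\le C$. As $\vartheta\to0$, the weight $w$ increases to $rL^{-3/2}$, which is at least $1$. So $u\in W^{1,2}(M)$, contradicting $(1)$. The claim and (\ref{lap}) with $\vartheta=1$ prove $(2)$.

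By $(2)$ and Stone's formula, the spectral measure of every $f$ with bounded support has a locally bounded density on $(0,\infty)$. Such $f$ are dense and $0$ is not an eigenvalue, so the spectrum is purely absolutely continuous.

Finally, $\vol(X\cap B(0,s))\ge cs^m$ for large $s$, so $\dist(\cdot,Z)$ is unbounded on $X$ by (\ref{tube}). By Lemma \ref{curv}, $M$ contains arbitrarily large, almost Euclidean balls. Truncated plane waves then show that the spectrum is $[0,\infty)$.
\end{proof}

\begin{rem}
The theorem does not extend to all real algebraic manifolds. Consider the surface of revolution $(1+z^2)(x^2+y^2)=2+z^2$. On functions of angular momentum $l$, the essential spectrum starts at $l^2$, while a test function supported near $z=0$ has Rayleigh quotient at most $\frac23l^2+C$. So there are infinitely many embedded eigenvalues. Proposition \ref{noconc} fails here because the cross-section at infinity is compact, which cannot happen for a complex affine variety.
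\end{rem}

\section{Appendix: results used in the proof}

\subsection{Subanalytic geometry.}
A subset of $\R^p$ is {\bf globally subanalytic} if it is subanalytic in the projective compactification of $\R^p$. We refer to \cite{bm,dm} for the basic properties of these sets.

\smallskip
{\bf (A1)} {\it Lipschitz stratifications} (Mostowski \cite{mos}, Parusi\'nski \cite{pa}). Every compact subanalytic set has a subanalytic Lipschitz stratification compatible with finitely many given compact subanalytic subsets. If there is a point stratum, such a stratification has property (E). The flow of a stratified Lipschitz field preserves the strata.

We apply this to the closures of the images of $X\cap\{r\ge1\}$ and $Z\cap\{r\ge1\}$ under the inversion $x\mapsto x/|x|^2$, with $\{0\}$ as a stratum, and then invert back. Property (E) is preserved, because inversion sends $1$-Lipschitz fields vanishing at $0$ to $C$-Lipschitz fields vanishing at $0$. This follows by scaling for points of comparable norm, and from $|v(x)|\le|x|$ for the other pairs.

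\smallskip
{\bf (A2)} {\it Monomial charts.} Let $\Sigma\subset\R^p$ be a bounded subanalytic set on which certain coordinates $\xi_a$ are positive. Then $\Sigma$ is a finite union of sets $\pi((0,1)^k)$, $k\ge0$, where $\pi$ is analytic near $[0,1]^k$ and each $\xi_a\circ\pi$ is a monomial times a function with no zero on $[0,1]^k$. This is obtained from Hironaka's rectilinearization theorem \cite[Theorem 0.2]{bm}, by making the product of the coordinates and the $\xi_a$ normal crossings on each quadrant \cite[Theorem 4.4]{bm}.

\smallskip
{\bf (A3)} {\it Uniform bounds} \cite{dm,yc}. The finite fibres of a globally subanalytic map have bounded cardinality. If $\Sigma$ is globally subanalytic of dimension at most $j$, then $\Sigma\cap B(x,s)$ has $j$-dimensional volume at most $Cs^j$, and for $t\le s$ it is covered by $C(s/t)^j$ balls of radius $t$. The constant does not depend on $x,s,t$.

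\subsection{Complex varieties and analysis.}
\mbox{}

{\bf (A4)} {\it Limits} \cite{ch}. The effective algebraic cycles of given dimension and bounded degree in projective space form a compact set, and their supports vary continuously.

\smallskip
{\bf (A5)} {\it Whitney extension} \cite[Chapter VI]{st}. Let $w$ be a vector field on a set $Q\subset\R^p$ such that $|w|\le1$, $|w(x)-w(y)|\le|x-y|$ and $|w(x)\cdot(y-x)|\le|x-y|^2$. There is a function of $C^{1,1}$ norm at most $C(p)$ that vanishes on $Q$ and has gradient $w$ there.

\smallskip
{\bf (A6)} {\it Sobolev inequality} \cite{ms}. On an $m$-dimensional minimally immersed submanifold of Euclidean space, in particular on a complex one, we have $\|\varphi\|_{m/(m-1)}\le C(m)\|\nabla\varphi\|_1$ for every compactly supported smooth $\varphi$.

\end{document}
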